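\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\mO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sol}{Sol}
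\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Stable Reduction and the Monodromy Theorem for Unit $F$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a stable reduction theorem for locally finitely generated unit $F$-modules in characteristic $p$. After an alteration of the base, such a module extends uniquely from the generic fibre of a smooth family to a flat module that is finitely generated over the relative differential operators. No condition is put on ramification or singularities. Over a curve this produces a canonical $V$-filtration with discrete rational jumps, and a module of nearby cycles. We identify this module with the lowest perverse cohomology of the full \'etale nearby cycles with $p$-torsion coefficients. That perverse sheaf is therefore constructible and has finite monodromy, although the nearby cycles complex is not constructible. The monodromy is trivial exactly when no base change is needed, and its eigencharacters give the roots of the $b$-function modulo $\bZ$.
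\end{abstract}

\tableofcontents

\section{Introduction}

Over the complex numbers, $b$-functions matter largely because they lead to an algebraic description of monodromy. The model for this article is the following result \cite{Kas}, \cite{Mal}.\\

\textbf{Theorem.} (Kashiwara, Malgrange) Let $Z=\{t=0\}$ be a smooth hypersurface in a smooth complex variety and let $\mM$ be a regular holonomic $\bD$-module. Then $\mM$ has a canonical $V$-filtration along $Z$, whose graded pieces correspond to the nearby cycles of the solution complex. The exponentials of the roots of the $b$-functions are the eigenvalues of monodromy.\\

Our aim is to construct the $V$-filtration and the monodromy in characteristic $p$. Here the role of holonomic modules is played by locally finitely generated unit $F$-modules, or \emph{lfgu modules}, where $F$ is the $q^{th}$-power Frobenius. The functor $\Sol$ of Emerton and Kisin \cite{EK} identifies them with constructible perverse $\bF_q$-sheaves. We first recall what is known.

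The theory of $b$-functions is well developed. Musta\c{t}\u{a} \cite{Mus} related the higher Euler operators on the graph module of a function to its $F$-jumping exponents. Stadnik \cite{Sta1}, whose paper is our starting point, constructed $b$-functions with rational roots for all lfgu modules, and Blickle and St\"abler \cite{BS} treated Cartier modules. Bitoun \cite{Bit} defined the roots for a function as $p$-adic integers. Takeuchi \cite{Tak} extended this definition to lfgu modules and proved finiteness and rationality.

Less is known about the rest of the theorem. Stadnik \cite{Sta2} constructed a $V$-filtration for unit $F$-modules that are vector bundles away from $Z$ and are tamely ramified along $Z$. He compared its degree zero part with the unipotent tame nearby cycles. St\"abler \cite{Stb} showed that test module filtrations have several of the formal properties of $V$-filtrations. An interpretation of the $p$-adic roots in terms of perverse sheaves, due to Kato, Quinlan-Gallego and Takeuchi, is announced in \cite{Tak}.

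There are three obstacles in general. First, nearby cycles with $p$-torsion coefficients are not constructible, even for the constant sheaf on a smooth family. Second, the roots of $b$-functions detect only characters of the inertia group, and these are trivial on wild inertia. Third, the monodromy is not controlled by the multiplicities in a resolution of singularities, even for plane curves. The following theorem overcomes all three.\\

\textbf{Definition.} Let $X\to S$ be a smooth morphism to a smooth variety. An lfgu module on $X$ is \emph{stable over $S$} if it is flat over $S$ and locally finitely generated over the sheaf $\bD_{X/S}$ of relative differential operators.\\

\textbf{Main Theorem \ref{main}.} (Stable reduction) Let $S$ be a variety over an algebraically closed field of characteristic $p$, let $X\to S$ be smooth, and let $\mM$ be an lfgu module on the generic fibre. There is a generically \'etale alteration $S'\to S$, with $S'$ smooth, such that the pullback of $\mM$ extends to a stable module on $X\times_SS'$. The extension is unique.\\

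Theorems of this shape are known for nearby cycles with coefficients prime to $p$ \cite{Org}, \cite{HS} and for overconvergent $F$-isocrystals \cite{Ked}. The closest results for Frobenius modules that we know concern relative test ideals over a dense open subset of the base \cite{PSZ}. The difficulty here lies in the remaining fibres.

Suppose now that $S$ is a curve, $t$ is a parameter at a point $0\in S$, and $Z$ is the fibre over $0$. Let $I$ be the full inertia group at $0$, and let $\mM$ be any lfgu module on $X$ on which $t$ is invertible. The special fibre of the stable extension is an lfgu module $\Psi(\mM)$ on $Z$, with an action of a finite quotient of $I$.\\

\textbf{Theorem \ref{vfil}.} (The $V$-filtration) Near $Z$, the module $\mM$ has a unique exhaustive, left continuous, decreasing filtration by locally finitely generated $\bD_{X/S}$-modules $V^\alpha$ such that
$$tV^\alpha=V^{\alpha+1}\qquad\text{and}\qquad m\in V^\alpha\iff F(m)\in V^{q\alpha}.$$
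Its jumps are rational numbers with a common denominator.\\

\textbf{Theorems \ref{comparison} and \ref{nos}.} (The monodromy theorem) Put $\mF=\Sol(\mM)$ and $\psi\mF=R\Psi(\mF)[-1]$, where $R\Psi$ is the full nearby cycles functor.
\begin{enumerate}
\item The complex $\psi\mF$ lies in perverse degrees $0$ and $1$, and there is an $I$-equivariant isomorphism $\Sol(\Psi(\mM))\cong\pH^0\psi\mF$.
\item In particular $\pH^0\psi\mF$ is constructible and $I$ acts on it through a finite quotient.
\item This action is trivial if and only if $\mM$ has a stable extension across $Z$ without base change.
\end{enumerate}

Statement (2) then holds for every constructible perverse sheaf and every function on any variety (Corollary \ref{singular}). The order of the monodromy is bounded in families (Corollary \ref{uniform}).

Finally we locate the $b$-function inside this representation. For $\lambda\in\bZ_{(p)}$, let $\chi_\lambda$ be the character $g\mapsto g(t^\lambda)/t^\lambda$ of $I$.\\

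\textbf{Theorem \ref{roots}.} The roots of the $b$-function of $\mM$ are, modulo $\bZ$, exactly the $\lambda\in\bZ_{(p)}$ such that $\Psi(\mM)$ has a nonzero quotient on which $I$ acts by $\chi_\lambda$.\\

This last statement concerns only tame characters, and we expect it to overlap with the work announced in \cite{Tak}. To our knowledge the preceding theorems are new.

Two examples show what can happen.\\

\textbf{Example \ref{wildexa}.} The Artin--Schreier equations $y^p-y=1/t$ and $y^p-y=x/t$ both give modules whose $b$-functions have integer roots. For the first, $\Psi$ has rank two and monodromy of order $p$. For the second, $\Psi$ has rank one and trivial monodromy.\\

\textbf{Example \ref{mtwexa}.} For $x^5+y^4+x^3y^2$ in characteristic $19$, the order of the monodromy is divisible by $9$. No multiplicity in the minimal embedded resolution is divisible by $9$.\\

\textbf{Strategy of proof.} Over a valuation ring with algebraically closed fraction field, we look for a finitely generated lattice $L$ with $L^{[1/q]}=L$. The degree estimates of Anderson \cite{And}, used for test ideals in \cite{BMS} and \cite{Bli}, reduce this to a problem in a finite-dimensional vector space. There, taking $[1/q]$ powers contracts the space of norms of Goldman and Iwahori \cite{GI} by a factor $1/q$. Over a spherically complete field with value group $\mathbb{R}$, the fixed norm comes from a finitely generated lattice. The existence of such a lattice is a first-order statement, so it holds over every algebraically closed valued field. This is the source of both rationality and finite monodromy. Zariski's compactness argument then gives the alteration.

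A stable module corresponds to an intermediate extension, and continues to do so after every further base change. This is what allows us to compute the lowest perverse cohomology of the nearby cycles.

Section 2 collects background. Section 3 proves the main theorem. Section 4 constructs the $V$-filtration and proves the monodromy theorem. Section 5 treats the Euler operators and ends with examples.

\begin{nota} We use the following conventions.
\begin{itemize}
\item[-] $k$ is an algebraically closed field of characteristic $p$, and $q$ is a power of $p$.
\item[-] A variety is an integral separated scheme of finite type over $k$. An alteration is a proper, surjective, generically finite morphism of varieties.
\item[-] Smooth morphisms are separated, of finite type, and of constant relative dimension. The relative dimension of $X\to S$ is $n$.
\item[-] $\bD$ denotes Grothendieck's differential operators, and $\partial^{[j]}$ a divided power of a derivation.
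\item[-] A subscript denotes base change, as in $X_T$, $R_A$, $\mM_T$.
\end{itemize}
\end{nota}

\section{Background}

\subsection{Unit $F$-modules}

Let $Y$ be a regular Noetherian scheme of characteristic $p$, with $q^{th}$-power Frobenius $F_Y$. A \emph{unit $F$-module} is a quasi-coherent sheaf $\mM$ with an additive map $F$ such that $F(rm)=r^qF(m)$ and the induced map $F_Y^*\mM\to\mM$ is an isomorphism. It is \emph{lfgu} if it is locally generated by finitely many sections under $\mO_Y$ and $F$.

For a submodule $N\subset\mM$, put $N^{[q^e]}=\mO_Y\cdot F^e(N)$. Since Frobenius is faithfully flat, $N^{[q^e]}\cong F_Y^{e*}N$. In particular $\Ann(F^em)=\Ann(m)^{[q^e]}$, and $F$ is injective.

\begin{thm}\label{unitfacts} (\cite[\S\S2, 3, 5]{Lyu}, \cite[\S6]{EK}, \cite[\S2]{AMBL})
\begin{enumerate}
\item Kernels and cokernels of morphisms of unit modules are unit. The lfgu property passes to unit submodules, unit quotients, pullbacks to regular schemes, and localizations at a function.
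\item If $Y$ is affine, an lfgu module has a \emph{root}: a finitely generated submodule $M$ with $M\subset M^{[q]}$ and $\bigcup_eM^{[q^e]}=\mM$.
\item Let $Y$ be smooth over $k$. A unit module is a $\bD_Y$-module by the rule $P(rF^e(m))=P(r)F^e(m)$ for $\mO_Y^{q^e}$-linear $P$. The map $\mN\mapsto\mN^{[q]}$ is an automorphism of its ordered set of $\bD_Y$-submodules. An lfgu module has finite length over $\bD_Y$.
\end{enumerate}
\end{thm}

\subsection{Stable modules}

Let $X\to S$ be smooth, where $S$ is a smooth variety with generic point $\eta$. Stable modules were defined in the introduction. A stable module $\mL$ is a subsheaf of its generic fibre $\mL_\eta$, which we regard as a unit module on $X$.

\begin{lem}\label{stable} Let $\mL$ be stable over $S$.
\begin{enumerate}
\item For every morphism $T\to S$ of smooth varieties, $\mL_T$ is stable over $T$.
\item $\mL$ has no nonzero unit submodule or unit quotient with zero generic fibre.
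\item If $\mL'$ is also stable, every morphism of unit modules $\mL_\eta\to\mL'_\eta$ maps $\mL$ into $\mL'$. In particular stable extensions are unique.
\item If $\mM$ is lfgu on $X$, any isomorphism $\mM_\eta\cong\mL_\eta$ extends over a dense open subset of $S$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Flatness is preserved by base change. The sheaf $\bD_{X/S}$ commutes with base change, and so does its action, by the formula in \ref{unitfacts}(3).

(2) The claim about submodules follows from flatness. For quotients we may assume $X$ and $S$ affine. Let $Q$ be a unit quotient with $Q_\eta=0$. It is finitely generated over $\bD_{X/S}$, in which $\mO_S$ is central. So it is killed by a single nonzero $c\in\mO(S)$. If $m\in Q$ is nonzero, choose a prime $\mathfrak p\supset\Ann(m)$. Then $c\in\Ann(F^em)\subset\mathfrak p^{q^e}$ for all $e$. Hence $c=0$ in $\mO_{X,\mathfrak p}$, which contradicts the flatness of $X\to S$.

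(3) Apply (2) to the image of $\mL$ in $\mL'_\eta/\mL'$.

(4) The kernel of $\mM\to\mL_\eta$ is lfgu. So it is locally generated under $\mO_X$ and $F$ by finitely many $\mO_S$-torsion sections, and it vanishes after shrinking $S$. The image and $\mL$ are lfgu submodules of $\mL_\eta$ with the same generic fibre. After shrinking $S$ again, each contains the generators of the other.
\end{proof}

\subsection{$[\frac1q]$ powers over a perfect base}\label{powers}

Let $A_0$ be a finitely generated $k$-domain with fraction field $K$, and fix an algebraic closure $\Kb$. Let $R$ be an \'etale $A_0[x_1,\dots,x_n]$-algebra and $\mM$ an lfgu module over $R_K$. Then $\mM_{\Kb}$ is an lfgu module over $R_{\Kb}$.

Let $A$ be any perfect ring with $A_0\subset A\subset\Kb$. The monomials $x^a$ with $0\le a_i<q^e$ form a basis of $R_A$ over $R_A^{q^e}$. So for an $R_A$-submodule $L\subset\mM_{\Kb}$ we have
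\begin{equation}\label{dec}
L^{[q^e]}:=R_AF^e(L)=\bigoplus_{0\le a_i<q^e}x^aF^e(L).
\end{equation}
In particular each $m\in\mM_{\Kb}$ is uniquely a sum $\sum x^aF(m_a)$ with $0\le a_i<q$. Put $\kappa(m)=m_{(q-1,\dots,q-1)}$. Then
$$\kappa(r^qm)=r\kappa(m),\qquad m_a=\kappa(x^{(q-1,\dots,q-1)-a}m).$$
Thus $\kappa^e(L)$ is the smallest $R_A$-submodule $L'$ with $L\subset L'^{[q^e]}$. It is the module usually written $L^{[1/q^e]}$.

The ring $\bD_{R_A/A}$ is the union of the matrix algebras $\End_{R_A^{q^e}}(R_A)$. Applying matrix units to the decomposition \eqref{dec} of $\mM_{\Kb}$ gives
\begin{equation}\label{dspan}
\bD_{R_A/A}\cdot L=\bigcup_e(\kappa^eL)^{[q^e]}.
\end{equation}

\subsection{Perverse $\bF_q$-sheaves}

Let $Y$ be separated of finite type over $k$. For $z\in Y$, let $Y_{(z)}$ be a strict localization and let $d(z)$ be the dimension of the closure of $z$. A bounded below complex $\mH$ of \'etale $\bF_q$-sheaves lies in $\pD^{\le0}$ if its stalk at each $z$ vanishes in degrees $>-d(z)$. It lies in $\pD^{\ge0}$ if $H^m_z(Y_{(z)},\mH)=0$ for all $z$ and all $m<-d(z)$. We do not assume constructibility.

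\begin{thm}\label{gabber} (\cite{Gab}, in particular 12.4; see also \cite[\S2]{Cas}) These conditions define a $t$-structure, which restricts to bounded constructible complexes. Every perverse subquotient of a constructible perverse sheaf is constructible. For a closed immersion $i$, the functor $i_*$ is $t$-exact and $i^!$ is left $t$-exact. If $\mG$ is perverse, then $i_*\pH^0i^!\mG$ is its largest subobject supported on the image of $i$.
\end{thm}

\begin{thm}\label{rh} (\cite[\S11]{EK}) For $Y$ smooth over $k$, the functor
$$\Sol(\mM)=R\mathcal{H}om_{\mO_{Y_{\text{\'et}}}[F]}(\mM_{\text{\'et}},\mO_{Y_{\text{\'et}}})[\dim Y]$$
is an anti-equivalence from bounded complexes with lfgu cohomology to bounded constructible complexes. It matches lfgu modules with constructible perverse sheaves, and $\Sol(\mO_Y)=\bF_q[\dim Y]$. For a morphism $g:Y'\to Y$ of smooth $k$-schemes,
$$g^*\Sol(\mM)\cong\Sol(Lg^*\mM[\dim Y'-\dim Y]).$$
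If $g$ is an immersion, then $\Sol\circ g_+\cong g_!\circ\Sol$.
\end{thm}

\section{Stable Lattices}

We first solve the lattice problem in a finite-dimensional vector space. We then pass to modules over a valuation ring, and finally to an arbitrary base.

\subsection{The finite-dimensional case}

\begin{pro}\label{key} Let $E$ be an algebraically closed field of characteristic $p$, and let $\fo$ be a valuation ring with fraction field $E$. Let $W$ be a finite-dimensional $E$-vector space with additive maps $\kappa_1,\dots,\kappa_r:W\to W$ such that
$$\kappa_i(c^qw)=c\,\kappa_i(w)\qquad\text{and}\qquad\sum_i\kappa_i(W)=W.$$
Then $W$ has a basis whose $\fo$-span $\Lambda$ satisfies $\sum_i\kappa_i(\Lambda)=\Lambda$.
\end{pro}
\begin{proof}
We may assume that $\fo\ne E$ and $W=E^d$ with $d>0$. Write $\kappa_i(w)=C_iw^{(1/q)}$, where $C_i$ is a matrix and the exponent is applied to each entry. The hypothesis says that $(C_1|\cdots|C_r)$ has rank $d$. The conclusion says that for some $g\in GL_d(E)$ the matrix
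$$\big(g^{-1}C_1g^{(1/q)}\,\big|\cdots\big|\,g^{-1}C_rg^{(1/q)}\big)$$
has entries in $\fo$ and has a $d\times d$ minor in $\fo^\times$. For fixed $d,r,q$, the proposition is therefore a first-order sentence in the language of valued fields. The theory of algebraically closed, nontrivially valued fields of characteristic $p$ is complete \cite{Rob}. So it suffices to treat one such field.

Take the field of Hahn series $E=k((z^{\mathbb R}))$, with $|z^a|=\exp(-a)$. It is algebraically closed and spherically complete. Call the $\fo$-span of a basis a lattice. Every ultrametric norm on $W$ has an orthogonal basis \cite[\S2.4.4]{BGR}, which can be made orthonormal because $|E^\times|=\mathbb R_{>0}$. So taking unit balls is a bijection from norms to lattices. Under this bijection the distance
$$\rho(\Lambda,\Lambda')=\min\{a\ge0: z^a\Lambda\subset\Lambda',\ z^a\Lambda'\subset\Lambda\}$$
becomes $\sup_{w\neq0}\big|\log\|w\|-\log\|w\|'\big|$. A Cauchy sequence of norms for this distance converges to a norm. Hence the lattices form a complete metric space.

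Put $\Phi(\Lambda)=\sum_i\kappa_i(\Lambda)$. Since $\fo$ is perfect, this is a finitely generated $\fo$-module. It spans $W$, so it is a lattice. The map $\Phi$ preserves inclusions, and $\Phi(z^a\Lambda)=z^{a/q}\Phi(\Lambda)$. Therefore
$$\rho(\Phi\Lambda,\Phi\Lambda')\le\rho(\Lambda,\Lambda')/q,$$
and $\Phi$ has a fixed point by the contraction principle.
\end{proof}

\subsection{Lattices over valuation rings}

We keep the notation of \S\ref{powers}.

\begin{df} Let $A$ be a perfect ring with $A_0\subset A\subset\Kb$. An \emph{$A$-model} of $\mM$ is a finitely generated $R_A$-submodule $L\subset\mM_{\Frac A}$ which is flat over $A$ and satisfies
$$\kappa(L)=L,\qquad\bigcup_e(\Kb L)^{[q^e]}=\mM_{\Kb}.$$
\end{df}

If $A\subset A'\subset\Kb$ with $A'$ perfect, then $A'L\cong L\otimes_AA'$ by flatness, and $\kappa(A'L)=A'\kappa(L)$. So $A'L$ is an $A'$-model.

\begin{pro}\label{valuation} Let $\fo$ be a valuation ring of $\Kb$ containing $A_0$. There is a finitely generated $A_0$-subalgebra $B\subset\fo$, with $\Frac B$ separable over $K$, such that $\mM$ has a model over the perfection $B^{1/p^\infty}$.
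\end{pro}
\begin{proof}
\emph{Step 1: reduction to a vector space.} Let $y_1,\dots,y_s$ generate $R$ over $A_0$. For an additive subgroup $\Lambda\subset\mM_{\Kb}$, put
$$\Phi(\Lambda)=\sum_{c\in\{0,\dots,q-1\}^s}\kappa(y^c\Lambda).$$
For perfect $A$ we have $R_A=\sum_cy^cR_A^q$, and so
\begin{equation}\label{phi}
\kappa(R_A\Lambda)=R_A\Phi(\Lambda).
\end{equation}

Let $m_1,\dots,m_l$ generate a root of $\mM$, and let $M$ be their span over $R_{\Kb}$. Since $M\subset M^{[q]}$, we have $\kappa(M)\subset M$. Let $M_d$ be the $\Kb$-span of the elements $y^bm_i$ with $|b|\le d$. Choose $d_0$ such that $\kappa(y^cm_i)\in M_{d_0}$ for all $i$ and all $c\in\{0,\dots,q-1\}^s$. Given such a $c$ and $|b|\le d$, write $b+c=qb'+c'$ with $c'\in\{0,\dots,q-1\}^s$. Then
$$\kappa(y^cy^bm_i)=y^{b'}\kappa(y^{c'}m_i),\qquad|b'|\le d/q+s.$$
Hence $\Phi(M_d)\subset M_d$ for $d=2(s+d_0)$.

The decreasing sequence of finite-dimensional spaces $\Phi^e(M_d)$ stabilizes, say at $W=\Phi^{e_0}(M_d)$. Thus $\Phi(W)=W$. By \eqref{phi}, the module $N=R_{\Kb}W$ equals $\kappa^{e_0}(M)$. So $M\subset N^{[q^{e_0}]}$, and $\bigcup_eN^{[q^e]}=\mM_{\Kb}$.

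\emph{Step 2: a model over $\fo$.} Apply \ref{key} to the maps $w\mapsto\kappa(y^cw)$ on $W$. We obtain a lattice $\Lambda\subset W$ with $\Phi(\Lambda)=\Lambda$. Put $L_\fo=R_\fo\Lambda$. It is torsion free over $\fo$, hence flat. We have $\Kb L_\fo=N$, and $\kappa(L_\fo)=L_\fo$ by \eqref{phi}. So $L_\fo$ is an $\fo$-model.

\emph{Step 3: approximation.} A finitely generated $R_\fo$-module that is flat over the valuation ring $\fo$ is finitely presented \cite[Tag 053E]{SP}. Every element of $\Kb$ has a $p^e$-th power that is separable over $K$. So $\fo$ is the filtered union of the rings $A=B^{1/p^\infty}$, with $B$ as in the statement. By \cite[8.5.2, 11.2.6]{EGA}, for one such $A$ there is a finitely presented $R_A$-module $L$, flat over $A$, with $L\otimes_A\fo\cong L_\fo$. By flatness, $L\subset L_\fo$.

Let $g_1,\dots,g_h$ generate $L$. The elements $g_i$ and the elements $\kappa(y^cg_i)$ generate the same $R_\fo$-module. This is expressed by finitely many linear relations. Enlarge $A$ so that their coefficients lie in $R_A$ and so that $g_i\in\mM_{\Frac A}$. Then $\kappa(L)=L$ by \eqref{phi}, and $L$ is an $A$-model.
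\end{proof}

\begin{lem}\label{descent} Let $A_1$ be a smooth $k$-algebra with $A_0\subset A_1\subset\Kb$. If $\mM$ has a model over $A=A_1^{1/p^\infty}$, then $\mM_{\Frac A_1}$ extends to a stable module over $R_{A_1}$.
\end{lem}
\begin{proof}
Let $L$ be the model. Since $\kappa(L)=L$, the modules $L^{[q^j]}$ increase with $j$. By \eqref{dspan} their union is $\mL_A=\bD_{R_A/A}L$. By \eqref{dec}, the $A$-module $L^{[q^j]}$ is a direct sum of twists of $L$ by an automorphism of $A$. So $\mL_A$ is flat over $A$.

Let $g_i$ be generators of $L$, and choose $e$ such that $F^e(g_i)\in\mM_{\Frac A_1}$ for all $i$. Let $L_1$ be the span of these elements over $R_{A_1}$. The ring $A$ is faithfully flat over $A_1$ because $A_1$ is regular. Moreover $\mM_{\Frac A_1}\otimes_{A_1}A=\mM_{\Frac A}$, and under this identification
$$L_1^{[q^j]}\otimes_{A_1}A=L^{[q^{e+j}]}.$$
It follows that $L_1\subset L_1^{[q]}$. Hence $\mL=\bigcup_jL_1^{[q^j]}$ is an lfgu module with $\mL\otimes_{A_1}A=\mL_A$.

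By faithful flatness, $\mL$ is flat over $A_1$. It is generated by $L_1$ over $\bD_{R_{A_1}/A_1}$, because $L^{[q^e]}$ generates $\mL_A$ over $\bD_{R_A/A}$. Its generic fibre is $\mM_{\Frac A_1}$, because $\Kb\mL_A=\mM_{\Kb}$.
\end{proof}

\subsection{Stable reduction over an arbitrary base}

\begin{thm}\label{main} Let $S$ be a variety with function field $K$, let $X\to S$ be smooth, and let $\mM$ be an lfgu module on $X_K$. There is a generically \'etale alteration $S'\to S$, with $S'$ smooth, such that $\mM_{k(S')}$ extends to a stable module on $X_{S'}$. The extension is unique.
\end{thm}
\begin{proof}
Cover $X$ by finitely many charts $\Spec R$ as in \S\ref{powers}, each lying over an affine open subset $\Spec A_0$ of $S$. Fix one chart. The space of valuation rings of $\Kb$ containing $A_0$ is quasi-compact, and those containing a given finitely generated subalgebra form an open subset. So \ref{valuation} provides finitely many algebras $B_j$ such that $\mM$ has a model over each $B_j^{1/p^\infty}$, and every such valuation ring contains some $B_j$.

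Choose generators $b_1,\dots,b_m$ of $B_j$ over $A_0$. They define a $\Kb$-point $(1:b_1:\cdots:b_m)$ of $\mathbb P^m_S$. Do this for all $j$ and all charts, and let $T$ be the closure of the resulting point in the product over $S$ of these projective spaces. Then $T\to S$ is a generically \'etale alteration. By \cite[Theorem 4.1]{dJ} there is a generically \'etale alteration $S'\to T$ with $S'$ smooth. Embed $k(S')$ in $\Kb$ over $k(T)$.

Fix a chart again, and let $s'\in S'$ lie over $\Spec A_0$. A valuation ring of $\Kb$ dominating $\mO_{S',s'}$ contains some $B_j$. The image of $s'$ in the corresponding projective space then lies where the first coordinate is nonzero. Hence $s'$ has an affine neighbourhood $\Spec A_1$ with $B_j\subset A_1$. By \ref{descent}, there is a stable extension on $\Spec R_{A_1}$.

These open sets cover $X_{S'}$. By \ref{stable}(3) the local extensions agree on overlaps, and the module obtained by gluing them is unique.
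\end{proof}

\section{Nearby Cycles}

From now on, unless stated otherwise, $S=\Spec O$ is a smooth affine curve, and $t\in O$ is an \'etale coordinate vanishing only at the point $0$. We allow ourselves to shrink $S$ around $0$. Let $X\to S$ be smooth, with fibre $Z$ over $0$. Let $\mM$ be an lfgu module on $X$ with $\mM=\mM[1/t]$. Fix a separable closure $K^s$ of the fraction field of the henselization of $S$ at $0$, and let $I$ be its Galois group.

By \ref{main} and \ref{stable}(1), there is a finite Galois cover $\pi:S'=\Spec O'\to S$, with $k(S')\subset K^s$, over which the generic fibre of $\mM$ has a stable extension $\mL$. We call such a cover \emph{stabilizing}. Let $\Gamma$ be its group and put $X'=X_{S'}$. Using \ref{stable}(4), we shrink $S$ so that the following hold.
\begin{itemize}
\item[-] $\pi$ is \'etale away from $0$.
\item[-] The reduced fibre over $0$ is defined by some $u\in O'$, and $tO'=u^\varepsilon O'$.
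\item[-] $\mL[1/t]=\mM\otimes_OO'$.
\end{itemize}
The embedding in $K^s$ singles out a point $0'$ over $0$. Its stabilizer $G\subset\Gamma$ is a quotient of $I$, and the fibre of $X'$ over $0'$ is $Z$. By \ref{stable}(3), the action of $\Gamma$ on $\mM\otimes_OO'$ preserves $\mL$.

\begin{df} The \emph{module of nearby cycles} $\Psi(\mM)$ is the restriction of $\mL$ to the fibre over $0'$. It is an lfgu module on $Z$, and $I$ acts on it through $G$.
\end{df}

By \ref{stable}(1) and (3), $\Psi(\mM)$ is independent of the cover and functorial in $\mM$. It does not change if $F$ is replaced by a power of $F$. The module $\mL/u\mL$ is the sum of the fibres over all points above $0$, so as a $\Gamma$-module it is induced from $\Psi(\mM)$.

\subsection{The $V$-filtration}

\begin{thm}\label{vfil} After shrinking $S$, there is a unique decreasing filtration $(V^\alpha)_{\alpha\in\mathbb R}$ of $\mM$ by quasi-coherent submodules such that:
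\begin{enumerate}
\item $\bigcup_\alpha V^\alpha=\mM$ and $V^\alpha=\bigcap_{\beta<\alpha}V^\beta$;
\item each $V^\alpha$ is a locally finitely generated $\bD_{X/S}$-module;
\item $tV^\alpha=V^{\alpha+1}$;
\item a section $m$ lies in $V^\alpha$ if and only if $F(m)$ lies in $V^{q\alpha}$.
\end{enumerate}
It is given by $V^\alpha=\mM\cap u^{\lceil\varepsilon\alpha\rceil}\mL$. Its jumps lie in $\frac1\varepsilon\bZ$, and $V^\alpha/V^\beta$ has finite length over $\bD_{X/S}$ for $\alpha\le\beta$.
\end{thm}
\begin{proof}
We may assume $X$ affine. Define $V^\alpha$ by the stated formula. Properties (1) and (3) are clear. The module $\mL/u\mL$ is a unit module on a smooth scheme, so $F$ is injective on it. Hence if $m\in u^a\mL\setminus u^{a+1}\mL$, then $F(m)\in u^{qa}\mL\setminus u^{qa+1}\mL$. Also $F$ preserves $\bigcap_au^a\mL$. This gives (4).

By \ref{unitfacts}(3), $\mL/u\mL$ has finite length over $\bD_Z=\bD_{X/S}/t\bD_{X/S}$. The quotient $V^\alpha/V^\beta$ embeds in some $u^a\mL/u^b\mL$, so it has finite length.

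The trace $\Tr=\sum_{g\in\Gamma}g$ is $\bD_{X/S}$-linear, and $\mL$ is finitely generated over $\bD_{X/S}$ because $O'$ is finite over $O$. Since $\pi$ is \'etale away from $0$, the ideal $\Tr(O')$ contains some $t^c$. Therefore
$$t^cV^0\subset\Tr(\mL)\subset V^0.$$
The middle term is finitely generated and has finite colength in $V^0$. So $V^0$ is finitely generated. Every $V^\alpha$ contains some $t^aV^0$ with finite colength, and (2) follows.

For uniqueness we use the growth of orders under Frobenius, as in \cite{Sta2}. By (1), a filtration is determined by the function $v(m)=\sup\{\alpha:m\in V^\alpha\}$, with values in $\mathbb R\cup\{\infty\}$. Let $v$ and $v'$ come from two filtrations as in the statement. By (1), (2) and (3), there is a constant $c$ with $v\le v'+c$ and $v'\le v+c$. By (4), $v(F^em)=q^ev(m)$, and likewise for $v'$. Letting $e\to\infty$ gives $v=v'$.
\end{proof}

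\begin{rem} Suppose $\mM$ is a vector bundle away from $Z$ and is tamely ramified along $Z$. Then a Kummer cover is stabilizing, $\mL$ is a vector bundle, and we recover the filtration of \cite{Sta2}. In the wild case the filtration need not be separated, and the Euler operators need not preserve it. See Example \ref{wildexa}.
\end{rem}

\subsection{Comparison with \'etale nearby cycles}

Let $\overline S$ be the normalization in $K^s$ of the henselization of $S$ at $0$. Put $\overline X=X_{\overline S}$, and let $\bar\imath$ and $\bar\jmath$ be the inclusions of its special fibre $Z$ and its generic fibre. For a complex $\mF$ on $X$, put
$$R\Psi(\mF)=\bar\imath^*R\bar\jmath_*(\mF|_{X_{K^s}}),\qquad\psi\mF=R\Psi(\mF)[-1].$$

\begin{thm}\label{comparison} Let $\mF=\Sol(\mM)$. Then $\psi\mF\in\pD^{\ge0}\cap\pD^{\le1}$, and there is a natural $I$-equivariant isomorphism
$$\Sol(\Psi(\mM))\cong\pH^0\psi\mF.$$
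Here $g\in I$ acts on the left side by $\Sol(g^{-1})$.
\end{thm}
\begin{proof}
Put $\mG=\Sol(\mL)$, and let $i:Z\to X'$ be the fibre over $0'$. Since $u$ is a nonzerodivisor on $\mL$, Theorem \ref{rh} gives
\begin{equation}\label{stalk}
i^*\mG[-1]=\Sol(\Psi(\mM)).
\end{equation}
The subobject $i_*\pH^0i^!\mG$ of $\mG$ is constructible by \ref{gabber}. So it corresponds to a unit quotient of $\mL$ supported on $Z$, which is zero by \ref{stable}(2). Hence
\begin{equation}\label{costalk}
i^!\mG\in\pD^{\ge1}.
\end{equation}

Let $S''\to S'$ be any further finite cover with $k(S'')\subset K^s$. The pullback $\mG''$ of $\mG$ to $X''=X_{S''}$ is $\Sol(\mL_{S''})$, and $\mL_{S''}$ is stable. So \eqref{costalk} holds for $\mG''$ as well.

Let $\overline\mG$ be the pullback of $\mG$ to $\overline X$, and let $z\in Z$. The scheme $\overline X_{(z)}$ is the inverse limit of the schemes $X''_{(z)}$, and the transition maps are finite and local. \'Etale cohomology commutes with this limit, and with the limit of the punctured spectra. Therefore
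$$H^m_z(Z_{(z)},\bar\imath^!\overline\mG)=H^m_z(\overline X_{(z)},\overline\mG)=\varinjlim H^m_z(X''_{(z)},\mG'')=0\qquad\text{for }m\le-d(z).$$
That is, $\bar\imath^!\overline\mG\in\pD^{\ge1}$.

The generic fibre of $\overline\mG$ is $\mF|_{X_{K^s}}$, so there is a triangle
\begin{equation}\label{triangle}
i^*\mG[-1]\longrightarrow\psi\mF\longrightarrow\bar\imath^!\overline\mG\xrightarrow{\ +1\ }.
\end{equation}
Its first term is perverse by \eqref{stalk}. Hence $\psi\mF\in\pD^{\ge0}$, and the first map is an isomorphism on $\pH^0$. The action of $\Gamma$ on $\mL$ makes $\overline\mG$ an $I$-equivariant extension of $\mF|_{X_{K^s}}$. So this map is equivariant.

For the upper bound we may assume $X$ affine. A root $M$ of $\mM_{S''}$ gives a resolution of $\mM_{S''}$ by two copies of $\mO[F]\otimes_{\mO}M$ \cite[\S5.3]{EK}. So on the \'etale site of $X''$ there is a triangle
$$\mF|_{X''}[-n-1]\longrightarrow R\mathcal Hom_{\mO}(M,\mO)\longrightarrow R\mathcal Hom_{\mO}(M,\mO)\xrightarrow{\ +1\ }.$$
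The scheme $X''_{(z)}[1/t]$ is affine and regular of dimension $n-d(z)$. On it, the last two terms have no cohomology in degrees $>n-d(z)$. Hence $H^m(X''_{(z)}[1/t],\mF)=0$ for $m>-d(z)$. Passing to the limit gives $R\Psi(\mF)\in\pD^{\le0}$.
\end{proof}

\begin{cor}\label{singular} Let $Y$ be any separated $k$-scheme of finite type, $f:Y\to\bA^1$ a morphism, and $\mF$ a constructible perverse $\bF_q$-sheaf on $Y$. Then $\psi_f\mF$ lies in perverse degrees $0$ and $1$. The sheaf $\pH^0\psi_f\mF$ is constructible, and $I$ acts on it through a finite quotient.
\end{cor}
\begin{proof}
The claims can be checked on a finite affine cover. So we may embed $Y$ as a closed subscheme of $X=\bA^n\times\bA^1$ in such a way that $f$ is the last coordinate $t$. Direct image along a closed immersion is $t$-exact and commutes with nearby cycles. Write the direct image of $\mF$ as $\Sol(\mN)$, and apply \ref{comparison} to $\mN[1/t]$.
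\end{proof}

\subsection{The monodromy and the stabilizing cover}

The next result is an analogue of the N\'eron--Ogg--Shafarevich criterion. Applied over finite covers of $S$, it shows that the monodromy measures exactly the ramification needed for stable reduction.

\begin{thm}\label{nos} The group $I$ acts trivially on $\Psi(\mM)$ if and only if, after shrinking $S$, the generic fibre of $\mM$ extends to a stable module on $X$. In that case the extension is $V^0\mM$.
\end{thm}
\begin{proof}
If there is a stable extension on $X$, we can take $S'=S$. Conversely, suppose that $G$ acts trivially on $\Psi=\Psi(\mM)$. We may assume that $X=\Spec R$ with $R$ \'etale over $O[x_1,\dots,x_n]$. Put $R_0=R/tR$.

\'Etale algebras lift uniquely along nilpotent ideals, so $R/t^cR\cong R_0\otimes_kO/t^c$ for all $c$. Hence
$$R\otimes_OO'/u^c\cong R_0\otimes_kO'/u^c,$$
with $\Gamma$ acting on the second factor. By hypothesis, $\mL/u\mL\cong\Psi\otimes_kO'/u$, again with $\Gamma$ acting on the second factor. Pull this back by the $e^{th}$ power of Frobenius. Since $\mL$ is a unit module, we get
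\begin{equation}\label{formal}
\mL/u^{q^e}\mL\cong(F_Z^{e*}\Psi)\otimes_kO'/u^{q^e},
\end{equation}
where both $\Gamma$ and $O'$ act only on the second factor.

Let $\delta\in\End_O(O')$. Since $\pi$ is Galois and \'etale away from $0$, we can write $u^c\delta=\sum_{g\in\Gamma}a_gg$ with $c\ge0$ and $a_g\in O'$. This operator is zero on $O'/u^c$. By \eqref{formal} with $q^e\ge c$, it is zero on $\mL/u^c\mL$. So the operator $1\otimes\delta$ on $\mM\otimes_OO'$ preserves $\mL$.

By Morita equivalence, an $\End_O(O')$-submodule of $\mM\otimes_OO'$ is the base change of its intersection with $\mM$. Thus $\mL=V^0\mM\otimes_OO'$. By faithful flatness $V^0\mM$ is a unit submodule of $\mM$, and it is flat over $S$. It is stable by \ref{vfil}(2).
\end{proof}

\begin{cor}\label{uniform} Let $S$ be a smooth variety of any dimension, $X\to S$ a smooth morphism, and $\mM$ an lfgu module on $X$. There is an integer $N$ with the following property. For every morphism $C\to S$ from a smooth curve and every closed point of $C$, with parameter $t$, the monodromy group of $\Psi(\mM_C[1/t])$ has order at most $N$.
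\end{cor}
\begin{proof}
By Noetherian induction, it suffices to fix a closed subvariety $T\subset S$ and treat the curves whose generic point maps into some dense open subset $T^\circ\subset T$. Apply \ref{main} to the restriction of $\mM$ to $X_{k(T)}$. We get an alteration $T'\to T$ and a stable module $\mL$. By \ref{stable}(4), we can choose $T^\circ$ so that over it $T'$ is finite \'etale and $\mL$ is the pullback of $\mM$.

By properness, $C\to T$ lifts to $C'\to T'$ for a finite separable cover $C'\to C$ of degree at most $\deg(T'/T)$. The module $\mL_{C'}$ is stable, so the inertia group of $C'$ acts trivially on $\Psi$. Its index in the inertia group of $C$ is at most $\deg(T'/T)$.
\end{proof}

\section{Euler Operators and Monodromy}

We return to the setting of Section 4. The questions here are local, so we assume that $X$ is affine with \'etale coordinates $x_1,\dots,x_n,t$.

\subsection{Roots of the $b$-function}

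Let $\mC$ be the ring of locally constant functions $\bZ_p\to\bF_p$. The binomial functions form a basis of it. We write $\varphi\mapsto\varphi(\theta)$ for the ring homomorphism $\mC\to\bD_X$ with $\binom\theta j=t^j\partial_t^{[j]}$. Its image is generated by the higher Euler operators. We have $\varphi(\theta)t=t\varphi(\theta+1)$. By \ref{unitfacts}(3),
\begin{equation}\label{euler}
\varphi(\theta)\big(x^at^bF^e(m)\big)=x^at^bF^e\big(\varphi(b+q^e\theta)m\big).
\end{equation}
The \emph{support} of a $\mC$-module is the set of points of $\bZ_p=\Spec\mC$ at which its localization is nonzero. The support of an extension is the union of the two supports.

Put $V^0\bD=\sum_j\bD_{X/S}\,t^j\partial_t^{[j]}$. This is a ring, $tV^0\bD=V^0\bD\,t$, and $\mC$ is central modulo $tV^0\bD$. Let $M\subset\mM$ be a coherent submodule that generates $\mM$ over $\bD_X[1/t]$, and put $U_M=V^0\bD\cdot M$. We use the $p$-adic formulation of \cite{Bit} and \cite{Tak}, with the usual variable $s=-\partial_tt=-\theta-1$.

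\begin{df} A $p$-adic integer $\lambda$ is a \emph{root of the $b$-function of $M$} if $-\lambda-1\in\Supp(U_M/tU_M)$. We write $\Sigma(\mM)$ for the image of this support in $\bZ_p/\bZ$.
\end{df}

Finiteness and rationality of the roots are due to Takeuchi \cite{Tak}, following \cite{Sta1} and \cite{Bit}. The $V$-filtration gives a short proof.

\begin{pro}\label{finite} The set of roots is finite and contained in $\bZ_{(p)}$. The set $\Sigma(\mM)$ does not depend on $M$.
\end{pro}
\begin{proof}
Put $U=U_M$, so that $U[1/t]=\mM$. The support of $t^aU/t^{a+1}U$ is $a+\Supp(U/tU)$. For another choice $M'$ we have $t^cU\subset U_{M'}\subset t^{-c}U$ for some $c$. This proves the independence.

The module $U$ is a directed union of finitely generated $\bD_{X/S}$-modules $U'$, each of which lies between $t^cV^0\mM$ and $t^{-c}V^0\mM$ for some $c$. By \ref{vfil} and additivity of length, every $U'/tU'$ has the same finite length as $V^0\mM/V^1\mM$. So $U/tU$ has finite length over $\bD_Z$. The idempotents of $\mC$ act on it $\bD_Z$-linearly, so its support is finite.

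The element $\partial_x^{[a]}F(m)$ equals $F(\partial_x^{[a/q]}m)$ if $q$ divides $a$, and is zero otherwise. Together with \eqref{euler}, this shows that $U^{[q]}=U_{M^{[q]}}$. Moreover
$$U^{[q]}/t^qU^{[q]}=\bigoplus_{0\le a_i,\,b<q}x^at^bF(U/tU).$$
By \eqref{euler}, this has support $\{0,\dots,q-1\}+q\Supp(U/tU)$. Hence $\Sigma(\mM)=q\Sigma(\mM)$, so multiplication by $q$ permutes this finite set. Each of its elements is therefore killed by some $q^e-1$.
\end{proof}

\subsection{Relationship to the monodromy}

\begin{lem}\label{zero} We have $0\in\Sigma(\mM)$ if and only if $\mM$ has a nonzero unit quotient supported on $Z$.
\end{lem}
\begin{proof}
Let $Q$ be such a quotient. It contains a nonzero element $w$ with $tw=0$. This element is killed by $\binom{\theta+j}j=\partial_t^{[j]}t^j$ for all $j\ge1$. These functions span the maximal ideal of $\mC$ at $-1$, so $-1\in\Supp Q$. For large $c$, the module $Q$ is a quotient of $\mM/t^cU_M$. Hence $0\in\Sigma(\mM)$.

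Conversely, suppose $0\in\Sigma(\mM)$. After multiplying $M$ by a power of $t$, we may assume that $0\in\Supp(U/tU)$, where $U=U_M$. Then $-1\in\Supp(\mM/U)$. Let $1\le j<q^e$, and let $\varphi$ be the indicator function of $-1+q^e\bZ_p$. By Lucas' theorem,
$$\varphi(\theta)\partial_t^{[j]}=t^{-j}\varphi(\theta-j)\binom\theta j=0.$$
Since $\bD_XU=\sum_j\partial_t^{[j]}U$, it follows that $-1\notin\Supp(\bD_XU/U)$. So $\bD_XU\ne\mM$.

The $\bD_X$-submodules $\mN$ with $\mN[1/t]=\mM$ are closed under finite intersections. By finite length there is a smallest one, and it is proper because $\bD_XU$ is. The automorphism $\mN\mapsto\mN^{[q]}$ of \ref{unitfacts}(3) permutes this family of submodules, so it fixes the smallest one. The quotient by that submodule is the required unit module.
\end{proof}

\begin{lem}\label{coinv} The module $\mM$ has a nonzero unit quotient supported on $Z$ if and only if the coinvariants $\Psi(\mM)_G$ are nonzero.
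\end{lem}
\begin{proof}
Let $i:Z\to X$ and $j:X\setminus Z\to X$ be the inclusions. Let $\mH$ be a constructible perverse sheaf on $X\setminus Z$. Since $j$ is affine, $j_!\mH$ is perverse by \ref{rh}. So the functor
$$P(\mH)=\pH^0(i^!j_!\mH)=\pH^0(i^*Rj_*\mH[-1])$$
is left exact, and gives the largest subobject of $j_!\mH$ supported on $Z$. Take $\mH=j^*\Sol(\mM)$, so that $j_!\mH=\Sol(\mM)$. By \ref{gabber} and \ref{rh}, the first condition in the lemma says that $P(\mH)\ne0$.

The cover $\pi$ is Galois and \'etale over $X\setminus Z$, so $\mH=(\pi_*\pi^*\mH)^\Gamma$. By left exactness, $P(\mH)=P(\pi_*\pi^*\mH)^\Gamma$. By finite base change, $P(\pi_*\pi^*\mH)$ is a direct sum indexed by the points of $S'$ above $0$. The summand at $0'$ is $\Sol(\Psi(\mM))$, by \eqref{stalk}, \eqref{costalk} and the analogue of \eqref{triangle} on $X'$. The group $\Gamma$ permutes the summands transitively. Hence
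\[P(\mH)=\Sol(\Psi(\mM))^G=\Sol(\Psi(\mM)_G).\qedhere\]
\end{proof}

\begin{thm}\label{roots} For $\lambda\in\bZ_{(p)}$ the following are equivalent.
\begin{enumerate}
\item $\lambda$ is congruent modulo $\bZ$ to a root of the $b$-function of $M$.
\item $\Psi(\mM)$ has a nonzero $\mO_Z[I]$-module quotient on which $I$ acts by $\chi_\lambda$.
\end{enumerate}
If $(q-1)\lambda\in\bZ$, they hold if and only if $\pH^0\psi\Sol(\mM)$ has a nonzero perverse subsheaf on which $I$ acts by $\chi_{-\lambda}$.
\end{thm}
\begin{proof}
Conditions (1) and (2) do not change when $F$ is replaced by a power. So assume $(q-1)\lambda\in\bZ$. Let $\mM t^\lambda$ be a copy of $\mM$ with the unit structure
$$F(mt^\lambda)=t^{(q-1)\lambda}F(m)\,t^\lambda.$$
The action of $\bD_{X/S}$ is unchanged. We have $(q^e-1)\lambda\equiv-\lambda$ modulo $q^e\bZ_p$, so \eqref{euler} gives $\varphi(\theta)(mt^\lambda)=(\varphi(\theta+\lambda)m)t^\lambda$. Hence $\Sigma(\mM t^\lambda)=\Sigma(\mM)+\lambda$, and (1) says that $0\in\Sigma(\mM t^\lambda)$.

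Choose the stabilizing cover so that $O'[1/t]$ contains an element $\tau$ with $\tau^{q-1}=t^{(q-1)\lambda}$. The map $m\mapsto\tau^{-1}mt^\lambda$ is an isomorphism between the pullbacks of $\mM$ and $\mM t^\lambda$ as unit modules. Since $g(\tau)=\chi_\lambda(g)\tau$, it gives
$$\Psi(\mM t^\lambda)\cong\Psi(\mM)\otimes\chi_{-\lambda}.$$
The equivalence of (1) and (2) now follows from \ref{zero} and \ref{coinv}.

The character $\chi_\lambda$ takes values in $\bF_q^\times$, so the largest quotient as in (2) is a unit module. The last assertion follows from \ref{comparison}.
\end{proof}

\begin{cor}\label{jumping} Let $f$ be a nonconstant function on a smooth variety $Y$ of dimension $n$. Let $\lambda\in(0,1]$ satisfy $(q-1)\lambda\in\bZ$. Then $\lambda$ is an $F$-jumping exponent of $f$ if and only if $\pH^{n-1}R\Psi_f(\bF_q)$ has a nonzero perverse subsheaf on which $I$ acts by $\chi_\lambda$.
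\end{cor}
\begin{proof}
Let $\gamma:Y\to Y\times\bA^1$ be the graph of $f$. Take $\mM=(\gamma_+\mO_Y)[1/t]$, and let $M$ be generated by the class of $1/(f-t)$. By \cite[Theorem 2.4.1]{Bit}, the roots are the negatives of the $F$-jumping exponents in $(0,1]\cap\bZ_{(p)}$. Away from $Z$ we have $\Sol(\mM)=\gamma_*\bF_q[n]$. Apply \ref{roots} to $-\lambda$.
\end{proof}

\subsection{Examples}

In these examples $q=p$.

\begin{exa}(The upper perverse cohomology) Let $X=\Spec k[x,t]$ and $\mM=\mO_X[1/t]$. Then $\mL=\mO_X$, and $\pH^0\psi\mF=\bF_p[1]$. At the generic point of $Z$, the sheaf $\pH^1\psi\mF$ has stalk $H^1(E,\bF_p)$. Here $E$ is a valued extension of $K^s$ with the same value group $\mathbb Q$, and its residue field is the separable closure of $k(x)$.

Let $c\in K^s$ have negative valuation. A solution of $y^p-y=cx$ in $E$, rescaled by an element of $K^s$, would reduce to a $p^{th}$ root of $x$. This is impossible. So the Artin--Schreier classes of $xt^{-j}$, for $j\ge1$, are linearly independent. Thus $\pH^1\psi\mF$ is not constructible, and the constructibility in \ref{singular} cannot be extended to it.
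\end{exa}

\begin{exa}\label{wildexa}(Two Artin--Schreier modules) Let $R=k[x,t]$ and $h\in R[1/t]$. Put $\mM_h=R[1/t]\oplus R[1/t]y$, with $F(1)=1$ and $F(y)=y+h$.

First take $h=1/t$. The cover $w^p-w=1/t$ is stabilizing, and $\mL$ is free on $1$ and $y-w$. So $\Psi(\mM_h)$ has rank two, and $I$ acts by a unipotent matrix of order $p$. The $V$-filtration jumps at $\bZ$ and at $\bZ-\frac1p$. The element $y$ lies in $V^{-1/p}$, but $t\partial_ty=1/t$ does not.

Now take $h=x/t$. From $y=F^{e+1}(y)-\sum_{i\le e}h^{p^i}$ we get $\partial_x^{[p^e]}y=-t^{-p^e}$. So the unit submodule $\mL=R[1/t]\oplus Ry$ is generated by $y$ over $\bD_{X/S}$, and it is stable with no base change. Here $\Psi(\mM_h)$ has rank one, the monodromy is trivial, and $\bigcap_\alpha V^\alpha=R[1/t]$. This also shows that $\Psi$ is not an exact functor.

In both cases all roots of the $b$-function are integers, by \ref{roots}.
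\end{exa}

\begin{exa}\label{mtwexa}(Monodromy not seen by a resolution) Let $p=19$, and consider $f=x^5+y^4+x^3y^2$ near the origin. This example is taken from \cite{MTW}. One checks that
$$f^8\equiv280\,(xy)^{18}\pmod{(x^{19},y^{19})}.$$
By induction on $e$, the power $f^{8(1+p+\cdots+p^{e-1})}$ is a nonzero scalar multiple of $(xy)^{p^e-1}$ modulo $(x^{p^e},y^{p^e})$. So the $F$-pure threshold is $8/18=4/9$. By \ref{jumping}, a character of order $9$ occurs in $\pH^1R\Psi_f(\bF_p)$.

The exceptional divisors of the minimal embedded resolution have multiplicities $4,5,10,15,20$. So the family of curves $f=t$ acquires semistable reduction near the origin after a base change of degree $60$. That base change does not stabilize the graph module of $f$.
\end{exa}

\end{document}
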